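\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\title{Generic regularity of harmonic map flow from surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the generic behaviour of two-dimensional harmonic map flow is governed by stable harmonic spheres. For any closed target and any smooth initial map, a generic smooth applied field, which may be arbitrarily small, leaves only singularities at which a stable harmonic sphere bubbles off. There is no restriction on the energy or on the bubble tree. In particular, the flow is generically smooth for all time when the target is a sphere of dimension at least three or has positive isotropic curvature. For the flow without a field, the initial data that produce a dominant bubble of Morse index $k$ form a set of codimension at least $k$. As a consequence, generic maps into $S^n$, $n\ge3$, with energy below $8\pi$ flow smoothly to a constant. Conversely, a nondegenerate stable sphere in a target of dimension at least three forces blow-up on an open set. For bumpy targets this gives a necessary and sufficient condition for generic regularity.
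\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Harmonic map flow from a surface can become singular only through the bubbling of harmonic spheres. This was proved by Struwe~\cite{Struwe}, and Chang--Ding--Ye~\cite{CDY} showed that it does happen in finite time. Much of the later theory describes a given singularity. The energy identity and the absence of necks for maps of bounded tension are due to Ding--Tian~\cite{DT} and Qing--Tian~\cite{QT}. Topping~\c ite{Topping} found a smooth target for which the body map is discontinuous. Continuity was proved by Song--Waldron~\cite{SW} for almost-holomorphic flows, and by Rupflin--Waldron--Woodward~\cite{RWW} for isolated bubbles in analytic targets. In the almost-holomorphic setting, He--Li--Song~\cite{HLS} recently improved the bound on the energy scale and proved that the tension field converges in $L^2$.

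These results leave open which singularities a typical solution meets, and whether it meets any. This matters whenever the flow is to be used as a deformation, because a singularity can change the homotopy class. For the target $S^2$, Rapha\"el--Schweyer~\cite{RS} constructed blow-up that is stable within the corotational class, and D\'avila--del Pino--Wei~\cite{DPW} constructed blow-up without symmetry. The formal and numerical study of van den Berg--Williams~\cite{BW} indicates that such blow-up is not generic. Xiang~\cite{Xiang} has shown that a boundary control can prevent it for certain corotational data. On the other hand, the examples of Topping~\cite{Topping} and Chen--Li~\cite{CL} blow up for reasons that survive perturbation. The answer must therefore depend on the target.

For mean curvature flow, the corresponding question was studied by Colding--Minicozzi~\cite{CM}, who allow small perturbations during the evolution, and by Chodosh--Choi--Mantoulidis--Schulze~\cite{CCMS} and Sun--Xue~\cite{SX}, who perturb the initial surface. We prove theorems of both kinds for harmonic map flow. Here there is no comparison principle, the blow-up rate is unknown, and the bubbles may depend on the sequence of times. Our arguments need none of this information.

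\subsection{Settings and known results}

Let $(\Sigma,g)$ be a closed connected surface, and let $N\subset\R^q$ be a closed connected Riemannian manifold, isometrically embedded. Write $P(y)$ for the orthogonal projection onto $T_yN$, $E(u)=\frac12\int_\Sigma|du|^2$ for the energy, and $\T(u)$ for the tension field. We consider the flow with an applied field $f$,
\begin{equation}\label{eq:flow}
\partial_tu=\T(u)+P(u)f,\qquad u(0)=u_0 .
\end{equation}
The case $f=0$ is harmonic map flow. The data range over
\[
u_0\in\X:=C^\infty(\Sigma,N),\qquad
f\in\F:=\bigcap_{j\ge0}H^j(\Sigma\times[0,\infty),\R^q).
\]
Both spaces are separable and completely metrizable. A property is \emph{generic} if it holds on a residual set.

There is a unique maximal smooth solution on an interval $[0,T)$, where $T=T(u_0,f)\le\infty$. On compact subintervals it depends smoothly on the data. Its \emph{smallest scale} is
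\[
\lambda(t):=\bigl(1+\|du(t)\|_\infty\bigr)^{-1}.
\]
If $T<\infty$, then $\lambda(t)\to0$ as $t\uparrow T$. Let $x(t)$ be a maximum point of $|du(t)|$. A \emph{profile} is a smooth local limit on $\R^2$ of the maps
\[
p\longmapsto u\bigl(\exp_{x(t_n)}(\lambda(t_n)p),t_n\bigr),
\qquad t_n\uparrow T,\quad\lambda(t_n)\to0,
\]
where each tangent plane is identified isometrically with $\R^2$. Every profile extends to a \emph{harmonic sphere}, by which we always mean a nonconstant harmonic map $S^2\to N$.

For a map $u$ and a section $v$ of $u^*TN$, put
\[
Jv=\nabla^*\nabla v-\sum_iR^N(v,u_i)u_i,\qquad Q(v)=\int\langle Jv,v\rangle .
\]
The \emph{index} of a harmonic map is the Morse index of $Q$. The map is \emph{stable} if its index is zero. A harmonic sphere is \emph{nondegenerate} if $\ker J$ consists only of the six-dimensional space generated by M\"obius transformations. By Sacks--Uhlenbeck~\cite{SU}, the infimum $e_N$ of the energies of harmonic spheres is positive. The same holds for nonconstant harmonic maps from $\Sigma$.

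We recall three facts about stability.
\begin{itemize}
\item Every stable harmonic map from a closed manifold into $S^n$, $n\ge3$, is constant (Leung~\cite{Leung}).
\item There is no stable harmonic sphere if $N$ has positive isotropic curvature and dimension at least four (Micallef--Moore~\cite{MM}). The same holds if $N$ is an irreducible symmetric space of compact type with $\pi_1=\pi_2=0$ (Burstall--Rawnsley--Salamon~\cite{BRS}).
\item In a K\"ahler manifold of positive holomorphic bisectional curvature, every stable harmonic sphere is holomorphic or antiholomorphic (Siu--Yau~\cite{SY}).
\end{itemize}

\subsection{Main results}

Our first theorem applies to every target and every energy, and to singularities at both finite and infinite time.

\begin{theorem}\label{thm:field}
For every $u_0\in\X$ and generic $f\in\F$, the solution of \eqref{eq:flow} has at least one of the following properties.
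\begin{itemize}
\item[(a)] One of its profiles is a stable harmonic sphere.
\item[(b)] $T=\infty$, and $u(t_n)$ converges smoothly to a stable harmonic map for some sequence $t_n\to\infty$.
\end{itemize}
The same holds for a generic pair $(u_0,f)$. In particular, if $N$ contains no stable harmonic sphere, then generically the flow is smooth for all time.
\end{theorem}

By the Kuratowski--Ulam theorem, it follows that for a generic field the conclusion holds for generic initial data. The last assertion covers the higher-dimensional spheres, all manifolds of positive isotropic curvature, and the compact simply connected simple Lie groups. If $N$ is K\"ahler with positive bisectional curvature, a generic finite-time singularity has a holomorphic or antiholomorphic bubble at its smallest scale. Thus the type of bubble studied in \cite{SW,HLS} appears with no smallness assumption.

Our second theorem concerns harmonic map flow itself, where only the initial map may be perturbed. We say that a solution has a \emph{dominant bubble} if $\lambda(t)\to0$ and
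\begin{equation}\label{eq:dominant}
\lim_{R\to\infty}\ \limsup_{t\uparrow T}\ \sup_{\Sigma\setminus B_{R\lambda(t)}(x(t))}\lambda(t)|du(t)|=0 .
\end{equation}
Any number of other bubbles may be present, provided their scales are much larger than $\lambda(t)$.

To measure codimension, we use the usual charts of $\X$, modelled on spaces of smooth sections. A subset $Z$ of a chart is \emph{$k$-thin} if there are a $k$-dimensional space $W$ of smooth sections and a constant $\kappa>0$ such that
\begin{equation}\label{eq:thin}
\dist_{C^2}(\xi-\xi',W)\ge\kappa\|\xi-\xi'\|_{C^2}\qquad(\xi,\xi'\in Z).
\end{equation}
Thus $Z$ is a Lipschitz graph over a subset of the quotient by $W$. A set has \emph{codimension at least $k$} if it is a countable union of $k$-thin sets. The closure of a $k$-thin set meets each translate of $W$ at most once, so a set of codimension at least one is meagre.

\begin{theorem}\label{thm:data}
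Let $f=0$ and $k\ge1$. The initial maps whose flow has a dominant bubble, with all profiles of index $k$, form a set of codimension at least $k$. If $N$ is the round $S^3$, then the initial maps whose flow has a dominant bubble form a set of codimension at least one.
\end{theorem}

The profiles need not be unique or nondegenerate, and $T=\infty$ is allowed. For round spheres, the two theorems give the following.

\begin{corollary}\label{cor:sphere}
Let $N=S^n$ with $n\ge3$.
\begin{itemize}
\item[(a)] For every $u_0\in\X$, there is an open dense set of fields $f\in\F$ for which $T=\infty$ and $E(u(t))\to0$.
\item[(b)] Let $f=0$ and consider initial maps with $E(u_0)<8\pi$. Those for which $|du|$ is unbounded form a set of codimension at least $n-2$. Outside a set of codimension at least one, the flow exists for all time and converges smoothly to a constant.
\end{itemize}
\end{corollary}

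The hypothesis on stable spheres cannot be dropped.

\begin{theorem}\label{thm:stable}
Let $\omega$ be a stable nondegenerate harmonic sphere with $\omega(S^2)\ne N$. For every $\varepsilon>0$, there are a nonempty open set $\mathcal U\subset\{E<E(\omega)+\varepsilon\}\subset\X$ and a neighbourhood $\mathcal V$ of $0$ in $\F$ such that $T(u_0,f)\le\varepsilon$ on $\mathcal U\times\mathcal V$.
\end{theorem}

Call $N$ \emph{bumpy} if every harmonic sphere is the composition of a nondegenerate one with a holomorphic or antiholomorphic self-map of $S^2$. This is the kind of nondegeneracy established for generic metrics by Moore~\cite{Moore}.

\begin{corollary}\label{cor:dichotomy}
Let $N$ be bumpy, with $\dim N\ge3$.
\begin{itemize}
\item[(a)] $T(u_0,f)=\infty$ for generic $(u_0,f)$ if and only if $N$ contains no stable harmonic sphere.
\item[(b)] $T(u_0,0)=\infty$ for generic $u_0$ with $E(u_0)<2e_N$ if and only if $N$ contains no stable harmonic sphere of energy less than $2e_N$.
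\end{itemize}
\end{corollary}

\begin{remark}
Two questions are not settled here. We do not prove that perturbing the initial map alone suffices for arbitrary bubble trees; Remark~\ref{rem:gap} explains the obstacle. Our results also give no regularity for the target $S^2$, in which all harmonic spheres are stable.
\end{remark}

The proofs of Theorems~\ref{thm:field} and~\ref{thm:data} rest on the terminal energy of a solution. It is upper semicontinuous in the data, and we show that it jumps at a solution with unstable bubbles. The use of a definite drop in a monotone quantity follows \cite{CM,CCMS}. To produce the drop, we follow the Rayleigh quotient of the difference of two flows, as in the logarithmic convexity method of Agmon--Nirenberg~\cite{AN}.

The main difficulty in Theorem~\ref{thm:field} is that a perturbation which is small in $C^\infty$ has amplitude $O(\lambda^j)$ for every $j$. It must grow to unit size before the bubble tree changes shape. We show that finiteness of the energy alone provides intervals on which this happens. In Theorem~\ref{thm:data}, the perturbation is moved back to time zero by backward uniqueness, an idea used for mean curvature flow in \cite{SX}. Theorem~\ref{thm:stable} adapts the neck mechanism of \cite{Topping,CL}.

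The paper is organized as follows. Section~\ref{sec:prelim} shows that the smallest scale and the negative spectrum of $J$ vary slowly. Section~\ref{sec:growth} estimates the growth of the difference of two flows. Theorems~\ref{thm:field}, \ref{thm:data} and~\ref{thm:stable} are proved in Sections~\ref{sec:field}, \ref{sec:data} and~\ref{sec:stable}. The corollaries are proved in Section~\ref{sec:cor}.

\section{Preliminaries and analytic inputs}\label{sec:prelim}

Until the end of Section~\ref{sec:data}, we fix a maximal solution $u$ of \eqref{eq:flow}. Constants may depend on $u$ and $f$, but not on time or on a second solution. A statement holds \emph{at late times} if it holds on some interval $[t_0,T)$.

\subsection{Terminal energy and linear estimates}

Since $\frac d{dt}E=-\|u_t\|_2^2+\int\langle f,u_t\rangle$, we have
\begin{equation}\label{eq:energy}
\frac d{dt}E(u)\le-\frac12\|u_t\|_2^2+\frac12\|f\|_2^2 .
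\end{equation}
Thus the energy is bounded and $\int_0^T\|u_t\|_2^2\,dt<\infty$. Define the \emph{terminal energy}
\begin{equation}\label{eq:terminal}
\mathcal E(u_0,f):=\inf_{0\le t<T}\Bigl(E(u(t))-\frac12\int_0^t\|f\|_2^2\,ds\Bigr).
\end{equation}
By \eqref{eq:energy}, the infimum is also the limit as $t\uparrow T$. For fixed $t$, the set $\{T>t\}$ is open and the expression in parentheses is continuous on it. Hence $\mathcal E$ is a real-valued upper semicontinuous function on $\X\times\F$.

To \emph{rescale by} $\lambda\le1$ means to use the metric $\lambda^{-2}g$, the time $s=t/\lambda^2$ and the field $\lambda^2f$. The rescaled surfaces have uniformly bounded geometry. On any of them, suppose that
\[
|\partial_sz-\Delta z|\le K(|z|+|dz|)+|k|\quad\text{on }\Sigma\times[0,S],\qquad S\le1 .
\]
Standard parabolic theory gives, with $C=C(K)$,
\begin{align}
\|z(S)\|_{C^1}&\le C\bigl(\|z(0)\|_{C^1}+\sup|k|\bigr),\label{eq:lin1}\\
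\|z(1)\|_{C^1}+\|z(1)\|_{L^2}&\le C\Bigl(\|z\|_{L^2(\Sigma\times[0,1])}+\sup|k|+\sup_s\|k(s)\|_{L^2}\Bigr)\quad\text{if }S=1.\label{eq:lin2}
\end{align}

For $y\in N$ and small $v\in T_yN$, let
\[
\Psi(y,v)=y+v+n(y,v)\in N,\qquad n(y,v)\perp T_yN,
\]
be the parametrization of $N$ as a graph over $T_yN$. The map $n$ is smooth and vanishes to second order at $v=0$.

\subsection{Slow variation of the smallest scale}

The natural clock and the speed of the solution at its smallest scale are
\[
\theta(t):=\int_0^t\frac{ds}{\lambda(s)^2},\qquad
\sigma(t):=\lambda^2\|u_t\|_\infty+\lambda^3\|du_t\|_\infty+\lambda\|u_t\|_2+\lambda\|f(t)\|_\infty .
\]
The function $\lambda$ is locally Lipschitz. Since $|\frac d{dt}\|du\|_\infty|\le\|du_t\|_\infty$, we have almost everywhere
\begin{equation}\label{eq:lambda}
\Bigl|\frac{d\lambda^2}{dt}\Bigr|\le2\sigma,\qquad
\Bigl|\frac{d\ln\lambda}{d\theta}\Bigr|\le\sigma .
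\end{equation}

\begin{lemma}\label{lem:slow}
At late times,
\begin{equation}\label{eq:past}
\tfrac12\lambda(t)\le\lambda(s)\le2\lambda(t)\qquad(t-\lambda(t)^2\le s\le t),
\end{equation}
and all derivatives of $u$ at time $t$ are bounded after rescaling by $\lambda(t)$. Moreover, as $t\uparrow T$,
\begin{equation}\label{eq:sigma}
\sigma(t)\to0,\qquad\theta(t)\to\infty,\qquad\int^T\sigma^2\,d\theta<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi(t)$ be the supremum of $|f|+|f_t|$ over $\Sigma\times[\max(t-1,0),t]$. By Sobolev embedding, $\phi\in L^2(0,\infty)$ and $\phi(t)\to0$ as $t\to\infty$.

Suppose the first inequality in \eqref{eq:past} holds at time $t$. After rescaling by $\lambda(t)$, the gradient is bounded on a time interval of length one. Interior estimates then bound all derivatives at time $t$. Differentiating \eqref{eq:flow} in time and applying \eqref{eq:lin2} to $\lambda(t)^2u_t$ gives
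\begin{equation}\label{eq:sigmabound}
\sigma(t)^2\le C\int_{t-\lambda(t)^2}^t\|u_t(s)\|_2^2\,ds+C\lambda(t)^2\phi(t)^2 .
\end{equation}

Assume first that $|du|$ is unbounded. Choose $t_0$ with $\lambda(t_0)=\min_{[0,t_0]}\lambda$. Such times exist arbitrarily close to $T$, with $\lambda(t_0)$ arbitrarily small. We claim that $\sigma\le1/10$ on $[t_0,T)$ if $t_0$ is late enough.

The first inequality in \eqref{eq:past} holds at $t_0$, so $\sigma(t_0)$ is small. Suppose $\sigma\le1/10$ on $[t_0,t]$. Then \eqref{eq:lambda} and the choice of $t_0$ give $\lambda(s)^2\ge\frac45\lambda(t)^2$ for $t-\lambda(t)^2\le s\le t$, so \eqref{eq:sigmabound} applies at $t$. Also $t-\lambda(t)^2\ge t_0-\lambda(t_0)^2$, so the integral in \eqref{eq:sigmabound} is small. The last term is small because $\phi\to0$ if $T=\infty$, and because $\lambda\to0$ if $T<\infty$. Thus $\sigma(t)\le1/20$, and the claim follows by continuity. The same estimate shows that $\sigma\to0$.

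If $|du|$ is bounded, then $T=\infty$ and $\lambda$ is bounded below. In this case \eqref{eq:sigmabound} holds with a larger constant, and again $\sigma\to0$. In both cases, \eqref{eq:past} now follows from \eqref{eq:lambda}.

If $T=\infty$, then $\theta\to\infty$ because $\lambda\le1$. If $T<\infty$, then \eqref{eq:lambda} gives $\lambda^2=o(T-t)$, and again $\theta\to\infty$. Finally, for a fixed late $s$, the set of $t$ with $t-\lambda(t)^2\le s\le t$ has bounded $\theta$-length. Integrating \eqref{eq:sigmabound} against $d\theta$ and using Fubini's theorem proves the last assertion.
\end{proof}

\subsection{The Jacobi operator and profiles}

Let $\mu_1(t)\le\mu_2(t)\le\cdots$ be the eigenvalues of $J$ along $u(t)$, and put
\[
\nu_j(t):=\min\{\lambda(t)^2\mu_j(t),0\}.
\]
Since $|du|\le\lambda^{-1}$, we have
\begin{equation}\label{eq:garding}
\|\nabla v\|_2^2\le Q(v)+C\lambda^{-2}\|v\|_2^2 .
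\end{equation}
In particular, $-C\le\nu_j\le0$.

\begin{lemma}\label{lem:spectrum}
For a smooth time-dependent section $v$ along $u$,
\begin{equation}\label{eq:dQ}
\frac d{dt}Q(v)=2\int\langle Jv,\nabla_tv\rangle+e(v),\qquad
\lambda^2|e(v)|\le C\sigma\bigl(\|\nabla v\|_2^2+\lambda^{-2}\|v\|_2^2\bigr).
\end{equation}
Each $\nu_j$ is locally Lipschitz, and $|d\nu_j/d\theta|\le C\sigma$ almost everywhere.
\end{lemma}

\begin{proof}
Use $\nabla_t\nabla_iv=\nabla_i\nabla_tv+R^N(u_t,u_i)v$ and differentiate the curvature term of $Q$. The remainder is bounded by
\[
C\int|u_t||du||v||\nabla v|+\bigl(|u_t||du|^2+|du||du_t|\bigr)|v|^2,
\]
which gives \eqref{eq:dQ}. Parallel transport in time identifies the spaces $L^2(u(t)^*TN)$ isometrically. Apply \eqref{eq:dQ} and \eqref{eq:garding} to parallel sections. The min-max principle then gives $\lambda^2|d\mu_j/d\theta|\le C\sigma(|\lambda^2\mu_j|+1)$. Together with \eqref{eq:lambda}, this proves the last statement.
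\end{proof}

\begin{lemma}\label{lem:limits}
Every sequence $t_n\uparrow T$ has a subsequence along which one of the following holds.
\begin{itemize}
\item $\lambda(t_n)\to0$, and the rescaled maps converge to a profile, which is a harmonic sphere.
\item $T=\infty$, and $u(t_n)$ converges smoothly to a harmonic map.
\end{itemize}
If $\nu_1(t_n)\to0$, then the limit is stable.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:slow} gives smooth compactness after rescaling, and the rescaled tension field is $O(\sigma)$. This proves the second alternative when $\lambda(t_n)$ stays bounded below. If $\lambda(t_n)\to0$, the limit $\omega:\R^2\to N$ is harmonic, has finite energy, and satisfies $|d\omega|\le1=|d\omega(0)|$. It extends over infinity by \cite{SU}.

Suppose $\nu_1(t_n)\to0$. A compactly supported section along the limit can be projected to a section along the approximating maps, so $Q\ge0$ on such sections. In the case of a profile, $Q$ is conformally invariant. By a logarithmic cutoff, as in \cite[Section~2.3]{HLS}, the sections vanishing near infinity are dense in $H^1(S^2)$. Hence $\omega$ is stable.
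\end{proof}

\section{Growth estimates for the difference of two flows}\label{sec:growth}

Let $\tilde u$ be a second solution of \eqref{eq:flow} with the same field, starting at a late time $t_1$. Set $w=\tilde u-u$ and $v=P(u)w$. We measure the difference by the scale-invariant quantities
\[
\zeta:=\|w\|_\infty+\lambda\|dw\|_\infty,\qquad
m:=\frac{\|v\|_2}{\lambda},\qquad
\Lambda:=\frac{\lambda^2Q(v)}{\|v\|_2^2},\qquad
V:=\frac{\|(\lambda^2J-\Lambda)v\|_2^2}{\|v\|_2^2}.
\]
Here $\lambda$, $J$ and $Q$ always refer to $u$. When $\zeta$ is small, $\tilde u=\Psi(u,v)$ and $|w|\le2|v|$.

\subsection{A differential inequality for the Rayleigh quotient}

\begin{lemma}\label{lem:frequency}
There are $\zeta_0>0$ and $C<\infty$ with the following property. At late times when $\zeta\le\zeta_0$, $v\ne0$ and $\Lambda\le0$, we have
\begin{align}
\frac{d\ln m}{d\theta}&\ge-\Lambda-C(\zeta+\sigma),\label{eq:growth}\\
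\frac{d\Lambda}{d\theta}&\le-V+C(\sigma+\zeta^2),\label{eq:frequency}\\
E(\tilde u)-E(u)&\le C\sigma m+\bigl(\tfrac12\Lambda+C\zeta\bigr)m^2 .\label{eq:taylor}
\end{align}
The first two inequalities hold almost everywhere.
\end{lemma}

\begin{proof}
Fix a time and rescale by the value of $\lambda$ at that time. All norms in this proof are rescaled norms. By \eqref{eq:garding} and $\Lambda\le0$,
\begin{equation}\label{eq:H1}
\|v\|_{H^1}\le C\|v\|_2,\qquad|\Lambda|\le C .
\end{equation}

Write $\T(u)=\Delta u+\Gamma(u)(du,du)$, with $\Gamma$ symmetric and extended smoothly to $\R^q$, and put
\[
\mathcal Lw:=\partial_sw-\Delta w-D\Gamma(u)[w](du,du)-2\Gamma(u)(du,dw).
\]
The rescaled field is bounded by $\sigma$. Subtracting the two equations gives
\[
|\mathcal Lw|\le C\bigl(|w|^2+|dw|^2+\sigma|w|\bigr).
\]
Decompose $w=v+n$, where $n=n(u,v)$. The operator $\mathcal L$ is the linearization of $\partial_su-\T(u)$, so $P(u)\mathcal Lv=\nabla_sv+Jv$. Differentiating $P(u)n=0$ removes the terms $\partial_sn$ and $\Delta n$ from $P(u)\mathcal Ln$. Therefore
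\[
|P(u)\mathcal Ln|\le C(|n|+|dn|)\le C|v|(|v|+|dv|).
\]
Using \eqref{eq:H1}, we obtain
\begin{equation}\label{eq:v}
\nabla_sv=-Jv+\mathcal R,\qquad\|\mathcal R\|_2\le C(\zeta+\sigma)\|v\|_2 .
\end{equation}

Pairing \eqref{eq:v} with $v$ gives $\frac d{ds}\ln\|v\|_2\ge-\Lambda-C(\zeta+\sigma)$. By \eqref{eq:dQ} and \eqref{eq:v},
\begin{align*}
\|v\|_2^2\,\frac d{ds}\frac{Q(v)}{\|v\|_2^2}
&=-2\|(J-\Lambda)v\|_2^2+2\int\langle(J-\Lambda)v,\mathcal R\rangle+e(v)\\
&\le-\|(J-\Lambda)v\|_2^2+\|\mathcal R\|_2^2+C\sigma\|v\|_2^2 .
\end{align*}
By \eqref{eq:lambda}, the variation of $\lambda$ contributes $O(\sigma)$ to the derivatives of $\ln m$ and $\Lambda$. This proves \eqref{eq:growth} and \eqref{eq:frequency}.

Finally, the path $r\mapsto\Psi(u,rv)$ has zero covariant acceleration at $r=0$. Taylor's formula gives
\[
E(\tilde u)\le E(u)-\int\langle\T(u),v\rangle+\tfrac12Q(v)+C\int(|v|+|dv|)^3 .
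\]
Since $\|\T(u)\|_2\le C\sigma$, this and \eqref{eq:H1} prove \eqref{eq:taylor}.
\end{proof}

\subsection{Escape along an unstable direction}

As long as the Rayleigh quotient stays negative, the difference grows. When it reaches a fixed size, the second solution has lost a fixed amount of energy.

\begin{proposition}\label{prop:escape}
Let $0<\gamma\le1$. For every sufficiently small $\eta>0$, there is $t_\eta<T$ such that the following holds. Suppose $t_1\ge t_\eta$ and
\[
\zeta(t_1)\le\eta,\qquad0<m(t_1)<\eta,\qquad\Lambda(t_1)<-\gamma .
\]
Let $[t_1,t_2)\subset[t_1,T)$ be the largest interval on which $\tilde u$ exists, $0<m<\eta$ and $\Lambda<-\gamma$. Then $t_2<T$, the solution $\tilde u$ extends past $t_2$, and on $[t_1,t_2]$ we have
\begin{equation}\label{eq:escape}
\zeta\le C\eta,\qquad
m(t)\ge m(t_1)e^{\gamma(\theta(t)-\theta(t_1))/2},\qquad
\int_{t_1}^{t_2}\zeta^2\,d\theta\le\frac{C\eta^2}\gamma .
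\end{equation}
Here $C$ does not depend on $\eta$. Either $\Lambda(t_2)=-\gamma$, or $m(t_2)=\eta$ and
\begin{equation}\label{eq:drop}
E(\tilde u(t_2))\le E(u(t_2))-\tfrac14\gamma\eta^2 .
\end{equation}
\end{proposition}

\begin{proof}
Suppose $\zeta\le\zeta_0$ on $[t_1,t]$, where $t<t_2$, and rescale by $\lambda(t)$. By \eqref{eq:past}, we have $|\partial_sw-\Delta w|\le C(|w|+|dw|)$ on the part of $[t-\lambda(t)^2,t]$ after $t_1$. Hence \eqref{eq:lin1} and \eqref{eq:lin2} give
\begin{equation}\label{eq:smoothing}
\zeta(t)\le
\begin{cases}
C\zeta(t_1),&t-\lambda(t)^2<t_1,\\
C\sup_{[t_1,t]}m,&t-\lambda(t)^2\ge t_1 .
\end{cases}
\end{equation}
In both cases $\zeta(t)\le C\eta<\zeta_0$. By continuity, $\zeta\le C\eta$ on all of $[t_1,t_2)$. In particular $|d\tilde u|\le C/\lambda$ there, so $\tilde u$ extends past $t_2$ if $t_2<T$.

For $\eta$ small and $t_\eta$ late, \eqref{eq:growth} gives $d\ln m/d\theta\ge\gamma/2$. This is the second estimate in \eqref{eq:escape}. It forces $t_2<T$, because $\theta\to\infty$. The first case of \eqref{eq:smoothing} occurs for a $\theta$-length of at most $4$, and in the second case $\zeta(t)\le Cm(t)$. The exponential growth of $m$ now gives the integral bound.

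At $t_2$, one of the conditions $m<\eta$ and $\Lambda<-\gamma$ fails. If $m(t_2)=\eta$, then \eqref{eq:taylor} gives \eqref{eq:drop}, provided $C\eta\le\gamma/8$ and $C\sigma\le\gamma\eta/8$.
\end{proof}

\section{Generic applied fields}\label{sec:field}

\subsection{Long intervals of nearly constant shape}

The integral $\int\sigma\,d\theta$ controls the change in the shape of $u$ at its smallest scale. We need intervals on which it is small and whose $\theta$-length is much larger than $|\ln\lambda|$.

\begin{lemma}\label{lem:windows}
For every $\delta_0>0$, there are intervals $[a_n,b_n]\subset[0,T)$ with $a_n\uparrow T$ such that the lengths $L_n=\theta(b_n)-\theta(a_n)$ satisfy
\begin{equation}\label{eq:windows}
\int_{a_n}^{b_n}\sigma\,d\theta\le\delta_0,\qquad
\frac{L_n}{1+|\ln\lambda(a_n)|}\longrightarrow\infty .
\end{equation}
\end{lemma}

\begin{proof}
If $\int^T\sigma\,d\theta<\infty$, then $\ln\lambda$ is bounded by \eqref{eq:lambda}. Since $\theta\to\infty$, any sufficiently late intervals with $L_n=n$ will do.

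Otherwise, divide a late interval $[t_0,T)$ into consecutive intervals $[a_n,b_n]$, on each of which $\int\sigma\,d\theta=\delta_0$. By \eqref{eq:lambda},
\[
|\ln\lambda(a_n)|\le C+n\delta_0 .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:sigma},
\[
\sum_n\frac{\delta_0^2}{L_n}\le\sum_n\int_{a_n}^{b_n}\sigma^2\,d\theta<\infty .
\]
The harmonic series diverges, so $L_n/n\to\infty$ along a subsequence. This subsequence satisfies \eqref{eq:windows}.
\end{proof}

\subsection{Discontinuity of the terminal energy}

\begin{proposition}\label{prop:kick}
Suppose $\limsup_{t\uparrow T}\nu_1(t)<0$. Then there are compactly supported fields $h_n\to0$ in $\F$ such that
\[
\limsup_{n\to\infty}\mathcal E(u_0,f+h_n)<\mathcal E(u_0,f).
\]
\end{proposition}

\begin{proof}
Choose $0<\gamma\le1$ with $\nu_1\le-3\gamma$ at late times. We fix small constants $\eta$ and $\delta_0$ below, and take the intervals of Lemma~\ref{lem:windows}. Put
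\[
\lambda_n=\lambda(a_n),\qquad\delta_n=\eta e^{-\gamma L_n/2}.
\]
By \eqref{eq:windows},
\begin{equation}\label{eq:flat}
\delta_n\lambda_n^{-j}\longrightarrow0\qquad\text{for every }j\ge0 .
\end{equation}

\medskip
\noindent\emph{Step 1. A perturbation that lowers the energy.}
Let $\varphi_n$ be a first eigensection of $J$ at time $a_n$, with $\|\varphi_n\|_2=\lambda_n$. After rescaling by $\lambda_n$, it has unit norm and solves an elliptic system whose coefficients are bounded with all derivatives. Hence all its rescaled derivatives are bounded.

Let $\tilde u_n$ be the solution with field $f$ and
\[
\tilde u_n(a_n)=\Psi(u(a_n),\delta_n\varphi_n).
\]
At time $a_n$, we have $m=\delta_n$, $\zeta\le C\delta_n$ and $\Lambda\le-3\gamma$. Proposition~\ref{prop:escape} applies for large $n$; call its exit time $c_n$. Integrate \eqref{eq:frequency}, discard $V$, and use \eqref{eq:escape} and \eqref{eq:windows}. This gives
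\[
\Lambda\le-3\gamma+C\delta_0+C\eta^2/\gamma\le-2\gamma
\quad\text{on }[a_n,\min(b_n,c_n)],
\]
if $\eta$ and $\delta_0$ are small.

If $c_n>b_n$, then \eqref{eq:escape} would give $m(b_n)\ge\eta$, contrary to the definition of $c_n$. Hence $c_n\le b_n$ and $\Lambda(c_n)\le-2\gamma$. It follows that $m(c_n)=\eta$ and
\begin{equation}\label{eq:dropn}
E(\tilde u_n(c_n))\le E(u(c_n))-\tfrac14\gamma\eta^2 .
\end{equation}

\medskip
\noindent\emph{Step 2. Realizing the perturbation by a field.}
Let $I_n=[a_n,a_n+\lambda_n^2]$. By \eqref{eq:lambda}, this interval lies in $[0,T)$ and $\lambda$ is comparable to $\lambda_n$ on it. Rescale by $\lambda_n$. Linear parabolic estimates for $\tilde u_n-u$ show that its spacetime $C^j$ norm on $\Sigma\times I_n$ is at most $C_j\delta_n$, for every $j$. They also show that $m\le C\delta_n$ there. In particular, $c_n>a_n+\lambda_n^2$ for large $n$.

Fix a smooth function $\chi$ on $[0,1]$ that equals $0$ near $0$ and $1$ near $1$. Let $\pi_N$ be the nearest point projection onto $N$. Define $\hat u_n=u$ before $I_n$, $\hat u_n=\tilde u_n$ after $I_n$, and
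\[
\hat u_n=\pi_N\Bigl(u+\chi\Bigl(\frac{t-a_n}{\lambda_n^2}\Bigr)(\tilde u_n-u)\Bigr)\quad\text{on }I_n .
\]
The field
\[
h_n:=\partial_t\hat u_n-\T(\hat u_n)-P(\hat u_n)f
\]
is smooth, tangent to $N$ along $\hat u_n$, and supported in $\Sigma\times I_n$. Extend it by zero. Then $\hat u_n$ is the solution of \eqref{eq:flow} with data $(u_0,f+h_n)$.

The expression defining $h_n$ vanishes when $\hat u_n$ is replaced by $u$. Returning to the original scale, we therefore have
\[
|\nabla^i\partial_t^lh_n|\le C_{i,l}\,\delta_n\lambda_n^{-2-i-2l}.
\]
By \eqref{eq:flat}, $h_n\to0$ in $\F$. Finally, \eqref{eq:dropn} gives
\[
\mathcal E(u_0,f+h_n)\le E(u(c_n))-\frac12\int_0^{c_n}\|f+h_n\|_2^2\,dt-\frac14\gamma\eta^2 .
\]
Since $c_n\to T$, the right-hand side tends to $\mathcal E(u_0,f)-\gamma\eta^2/4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:field}}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
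A real-valued upper semicontinuous function on a complete metric space is continuous at every point of a residual set. Apply this to $\mathcal E(u_0,\cdot)$ on $\F$, or to $\mathcal E$ on $\X\times\F$. At a point of continuity, Proposition~\ref{prop:kick} shows that $\nu_1(t_n)\to0$ along some sequence $t_n\uparrow T$. Lemma~\ref{lem:limits} then gives (a) or (b).
\end{proof}

\section{Generic initial data}\label{sec:data}

In this section $f=0$, and we write $\mathcal E(u_0)=\lim_{t\uparrow T}E(u(t))$. Let $\mathcal B_k$ be the set of initial maps whose flow satisfies
\[
\liminf_{t\uparrow T}\bigl(\nu_{k+1}(t)-\nu_k(t)\bigr)>0 .
\tag{$\mathrm G_k$}\label{eq:gap}
\]
We first prove that $\mathcal B_k$ has codimension at least $k$. We then verify \eqref{eq:gap} for dominant bubbles.

\subsection{An invariant cone}

\begin{lemma}\label{lem:cone}
Let $u_0\in\mathcal B_k$ correspond to the section $\xi$ in a chart of $\X$. There are a $k$-dimensional space $W$ of smooth sections and $\kappa>0$ such that
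\begin{equation}\label{eq:cone}
\mathcal E(\xi+a)\le\mathcal E(\xi)-\kappa
\end{equation}
for every smooth section $a$ with $\|a\|_{C^2}<\kappa$ and $\dist_{C^2}(a,W)<\kappa\|a\|_{C^2}$.
\end{lemma}

\begin{proof}
Choose $0<\gamma\le1$ with $\nu_{k+1}-\nu_k\ge4\gamma$ at late times, and put $b=(\nu_k+\nu_{k+1})/2$. Then $b\le-2\gamma$, and $\lambda^2J$ has no spectrum in $(b-2\gamma,b+2\gamma)$. Define
\[
\mathcal C(t):=\bigl\{v\in H^1(u(t)^*TN):\lambda^2Q(v)<b(t)\|v\|_2^2\bigr\}.
\]
This is an open cone that does not contain $0$.

\medskip
\noindent\emph{Step 1. The cone is preserved.}
Let $\tilde u$ be as in Proposition~\ref{prop:escape}, with $v(t_1)\in\mathcal C(t_1)$. Whenever $b-\gamma\le\Lambda\le b$, the spectral theorem gives $V\ge\gamma^2$. At such times, \eqref{eq:frequency} and Lemma~\ref{lem:spectrum} give
\[
\frac d{d\theta}(\Lambda-b)\le-\gamma^2+C(\sigma+\eta^2)<0,
\]
if $\eta$ is small and $t_1$ is late. Hence $\Lambda<b\le-2\gamma$ on $[t_1,t_2]$, and \eqref{eq:drop} holds. Fix such an $\eta$. If $t_1$ is so late that $E(u(t_1))\le\mathcal E(u_0)+\gamma\eta^2/8$, we conclude that
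\begin{equation}\label{eq:lower}
E(\tilde u(t_2))\le\mathcal E(u_0)-\tfrac18\gamma\eta^2 .
\end{equation}

\medskip
\noindent\emph{Step 2. The cone can be reached from time zero.}
Let $S(t,s)$ be the solution operator of the linearized equation $\nabla_tv+Jv=0$. Fix a time $t'$ late enough for Step~1. Let $Y$ be the span of the first $k$ eigensections at $t'$. Then $Y\setminus\{0\}\subset\mathcal C(t')$. By continuity, we can fix $t_1>t'$ so close to $t'$ that $S(t_1,t')$ maps $Y\setminus\{0\}$ into $\mathcal C(t_1)$.

The image of the smooth sections under $S(t',0)$ is dense in $L^2$. Indeed, take a section orthogonal to this image as terminal value at $t'$ for the adjoint equation $-\nabla_t\psi+J\psi=0$. Then $\psi(0)=0$. The adjoint equation is a parabolic system in reversed time, with smooth coefficients on $\Sigma\times[0,t']$. By the backward uniqueness theorem of Lions--Malgrange~\cite{LM}, a solution of such a system that vanishes at its final time vanishes identically. Thus $\psi(t')=0$.

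The operator $S(t_1,t')$ is bounded from $L^2$ to $H^1$. We may therefore approximate a basis of $Y$ and obtain a $k$-dimensional space of smooth initial variations whose nonzero elements are mapped into $\mathcal C(t_1)$ by $S(t_1,0)$. Let $W$ be the corresponding space in the chart.

\medskip
\noindent\emph{Step 3. Conclusion.}
The map from the initial section to the solution at time $t_1$ is Fr\'echet differentiable at $\xi$, from $C^2$ to $C^1$. The unit sphere of $W$ is compact and $\mathcal C(t_1)$ is open. Hence, if $\kappa$ is small and $a$ is as in the statement, the solution $\tilde u$ starting from $\xi+a$ exists up to $t_1$ and satisfies
\[
v(t_1)\in\mathcal C(t_1),\qquad\zeta(t_1)\le\eta,\qquad0<m(t_1)<\eta .
\]
Taking also $\kappa\le\gamma\eta^2/8$, we obtain \eqref{eq:cone} from \eqref{eq:lower}.
\end{proof}

\begin{proposition}\label{prop:codim}
The set $\mathcal B_k$ has codimension at least $k$.
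\end{proposition}

\begin{proof}
Cover $\X$ by countably many charts and work in one of them. After decreasing $\kappa$, the conclusion of Lemma~\ref{lem:cone} persists under a small change of $W$. We may thus take $\kappa$ rational and $W$ in a fixed countable dense family.

Group the points of $\mathcal B_k$ according to $(W,\kappa)$. Divide each group into countably many sets $Z$, each of $C^2$-diameter less than $\kappa$, on which the oscillation of $\mathcal E$ is less than $\kappa$. If \eqref{eq:thin} failed for $\xi,\xi'\in Z$, then \eqref{eq:cone} with $a=\xi'-\xi$ would give $\mathcal E(\xi')\le\mathcal E(\xi)-\kappa$. This is impossible, so each $Z$ is $k$-thin.
\end{proof}

\subsection{The spectrum of a dominant bubble}

Let $\omega:\R^2\to N$ be a harmonic sphere. Denote by $\nu_j(\omega)$ the $j$th min-max value of $Q(v)/\|v\|_{L^2(\R^2)}^2$ over compactly supported sections. Since $|d\omega|\to0$ at infinity, the essential spectrum of $J$ is $[0,\infty)$. As in the proof of Lemma~\ref{lem:limits}, the index may be computed on compactly supported sections. Thus $\nu_j(\omega)$ is a negative eigenvalue for $j\le\ind\omega$, and is zero for $j>\ind\omega$.

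\begin{lemma}\label{lem:convergence}
Suppose $u$ has a dominant bubble, and let $\omega$ be a profile along $t_n\uparrow T$. Then $\nu_j(t_n)\to\nu_j(\omega)$ for every $j$.
\end{lemma}

\begin{proof}
Projecting compactly supported sections gives $\limsup\nu_j(t_n)\le\nu_j(\omega)$. For the opposite inequality, we may pass to a subsequence and assume that $\nu_j(t_n)$ has a negative limit.

Rescale by $\lambda(t_n)$. Let $\varphi$ be one of the first $j$ orthonormal eigensections, with eigenvalue $\mu\le-c<0$. Let $\chi$ vanish on $B_R(x(t_n))$, equal one outside $B_{2R}(x(t_n))$, and satisfy $|d\chi|\le C/R$. By \eqref{eq:dominant}, for $R$ and then $n$ large,
\[
-\frac c2\int\chi^2|\varphi|^2\le Q(\chi\varphi)
=\mu\int\chi^2|\varphi|^2+\int|d\chi|^2|\varphi|^2 .
\]
Hence $\int\chi^2|\varphi|^2\le C/(cR^2)$, and no mass escapes to infinity. By elliptic estimates, the first $j$ eigensections subconverge to orthonormal eigensections along $\omega$. This gives $\nu_j(\omega)\le\lim\nu_j(t_n)$.
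\end{proof}

\subsection{Proof of Theorem~\ref{thm:data}}

\begin{proof}[Proof of Theorem~\ref{thm:data}]
Suppose $u$ has a dominant bubble. By Lemmas~\ref{lem:limits} and~\ref{lem:convergence}, condition \eqref{eq:gap} holds as soon as $\nu_k(\omega)<\nu_{k+1}(\omega)$ for every profile $\omega$. This is the case if every profile has index $k$. The first assertion now follows from Proposition~\ref{prop:codim}.

Let $N=S^3$. By Calabi~\cite{Calabi}, every harmonic sphere is a holomorphic or antiholomorphic map onto a great $2$-sphere. The operator $J$ splits into a tangential and a normal part. The tangential part is nonnegative, because such a map minimizes energy in its degree. The normal part is the scalar operator $-\Delta-|d\omega|^2$ on $\R^2$. Its form is negative on a logarithmic cutoff of the constant function, so it has a negative lowest eigenvalue. The ground state of a scalar Schr\"odinger operator is simple. Thus $\nu_1(\omega)<\nu_2(\omega)$ for every profile, and $u_0\in\mathcal B_1$.
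\end{proof}

\begin{remark}\label{rem:gap}
Condition \eqref{eq:gap} is used only to keep the difference inside the cone until it reaches size $\eta$. For a general bubble tree, every gap in the negative spectrum might close infinitely often, and a direction that is unstable at one time might later cease to be so. An applied field avoids this problem, since it can act at the beginning of one of the intervals in Lemma~\ref{lem:windows}. We do not have a lower bound, strong enough for this purpose, on the effect of the initial map at such a time.
\end{remark}

\section{Stable singularities}\label{sec:stable}

Let $\omega$ be as in Theorem~\ref{thm:stable}. We attach a concentrated copy of $\omega$, by a neck of small energy, to a point outside its image. Stability prevents the bubble from moving, while a smooth solution would have to shorten the neck.

We use the following case of the no-neck theorem of Qing--Tian~\cite{QT}. Suppose that maps from a disk have bounded energy and tension fields bounded in $L^2$. Suppose also that they converge weakly to a constant $y$, and that all the energy goes into a single bubble $z:\R^2\to N$ at the centre. Then $z(\infty)=y$.

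\subsection{Local minimality}

\begin{lemma}\label{lem:isolated}
There is $\varepsilon_1>0$ with the following property. If $z\in H^1(S^2,N)$ satisfies $\|z-\omega\|_{H^1}\le\varepsilon_1$ and $E(z)\le E(\omega)$, then $z=\omega\circ M$ for a M\"obius transformation $M$.
\end{lemma}

\begin{proof}
Suppose first that $z$ is close to $\omega$ in $C^2$. By the implicit function theorem, $z=\Psi(\omega\circ M,v)$, where $M$ is close to the identity and $v$ is small and orthogonal to the Jacobi fields along $\omega\circ M$. Stability and nondegeneracy give $Q(v)\ge c\|v\|_{H^1}^2$. Taylor's formula then gives $E(z)\ge E(\omega)+c'\|v\|_{H^1}^2$, so $v=0$.

In general, let $z(t)$ be the harmonic map flow on $S^2$ starting from $z$. By Struwe's existence, regularity and uniqueness theory~\cite{Struwe}, there is a fixed $t_0>0$ such that $z(t_0)\to\omega$ smoothly as $z\to\omega$ in $H^1$. Since $E(z(t_0))\le E(z)\le E(\omega)$, the first case gives $z(t_0)=\omega\circ M$. The energy is then constant on $[0,t_0]$, so $z=z(t_0)$.
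\end{proof}

\subsection{Proof of Theorem~\ref{thm:stable}}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $\Pi:\R^2\to S^2$ be inverse stereographic projection, and put $\omega_O=\omega\circ O\circ\Pi$ for $O\in SO(3)$. Let $D_K\subset\R^2$ be the disk of radius $K$. Choose $K$ large and then $\varepsilon_2$ small, so that the following two properties hold.
\begin{itemize}
\item No constant map is within $2\varepsilon_2$ of any $\omega_O$ in $L^2(D_K)$.
\item If $z:\R^2\to N$ satisfies $E(z)\le E(\omega)$ and $\|z-\omega_O\|_{H^1(D_K)}\le2\varepsilon_2$, then $z=\omega\circ M\circ\Pi$ for a M\"obius transformation $M$.
\end{itemize}
For the second property, observe that the energy of $z$ outside $D_K$ is at most that of $\omega_O$ plus $C\varepsilon_2$. By the Poincar\'e inequality on $S^2$, Lemma~\ref{lem:isolated} applies to $z\circ\Pi^{-1}\circ O^{-1}$.

For $U\in\X$, define
\[
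\mathsf d(U):=\inf\bigl\|U(\exp_x(r\,\cdot))-\omega_O\bigr\|_{H^1(D_K)} .
\]
The infimum runs over $x\in\Sigma$, isometries $\R^2\to T_x\Sigma$, rotations $O$, and radii $0<r\le\operatorname{inj}(\Sigma)/(2K)$. The function $\mathsf d$ is Lipschitz for the $C^1$ distance.

Fix $x_0\in\Sigma$ and $y\in N\setminus\omega(S^2)$. There are maps $U_n\in\X$ with
\[
U_n=y\ \text{ outside }B_{1/n}(x_0),\qquad E(U_n)\to E(\omega),\qquad\mathsf d(U_n)\to0 .
\]
To construct them, insert a sufficiently concentrated copy of $\omega$ and cut it off to its value at infinity. Then join this value to $y$ along a fixed path, parametrized by a logarithmic cutoff.

Suppose the theorem fails. Then there are $u_{0,n}$ with $\|u_{0,n}-U_n\|_{C^1}\le1/n$ and fields $f_n\to0$ whose solutions $u_n$ are smooth on $[0,1/n]$. By \eqref{eq:energy},
\begin{equation}\label{eq:displacement}
\sup_{t\le1/n}\|u_n(t)-y\|_2^2\le\frac Cn\Bigl(D_n+\frac1n\Bigr),\qquad
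D_n:=\int_0^{1/n}\|\partial_tu_n\|_2^2\,dt\le C .
\end{equation}

\medskip
\noindent\emph{Step 1. The bubble persists.}
Let $s_n\in[0,1/n]$ satisfy $\mathsf d(u_n(s_n))\le\varepsilon_2$. Choose $x_n$, $r_n$ and $O_n$ for which the norm defining $\mathsf d$ is at most $2\varepsilon_2$. By \eqref{eq:displacement} and the first property above, $r_n\to0$.

A subsequence of the rescaled maps converges weakly to a map $z:\R^2\to N$, and \eqref{eq:energy} gives
\[
E(z)\le\liminf E(u_n(s_n))\le\limsup E(u_n(s_n))\le E(\omega).
\]
By the second property, $z=\omega\circ M\circ\Pi$. Thus no energy is lost, and the convergence is strong in $H^1_{\mathrm{loc}}$. The map $M\circ\Pi$ is a translation and dilation of the plane, followed by $\Pi$ and a rotation. Adjusting $x_n$ and $r_n$ accordingly, we find
\begin{equation}\label{eq:persist}
\mathsf d(u_n(s_n))\to0,\qquad E(u_n(s_n))\to E(\omega).
\end{equation}

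Since $\mathsf d(u_{0,n})\to0$, it follows that for large $n$ the continuous function $\mathsf d(u_n(t))$ never reaches $\varepsilon_2$ on $[0,1/n]$. Applying \eqref{eq:persist} with $s_n=1/n$ and using \eqref{eq:energy}, we obtain $D_n\to0$.

\medskip
\noindent\emph{Step 2. The neck gives a contradiction.}
Since $D_n\to0$ and $f_n\to0$, we can choose $s_n\in[0,1/n]$ with $\|\T(u_n(s_n))\|_2^2=o(n)$. Let $x_n$, $r_n$ and $z$ be as in Step~1. Dilate an isothermal disk of radius $n^{-1/2}$ about $x_n$ to the unit disk.

The tension fields of the resulting maps tend to zero in $L^2$. By \eqref{eq:displacement}, the maps converge to $y$ in $L^2$ on every fixed disk. As $z$ is nonconstant, this forces $r_n\sqrt n\to0$. Thus $z$ is a bubble of this sequence, and by \eqref{eq:persist} it carries all the energy. The no-neck theorem gives $y=z(\infty)\in\omega(S^2)$, contrary to the choice of $y$.
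\end{proof}

\section{Applications to spheres and bumpy targets}\label{sec:cor}

\subsection{Flows of low energy}

\begin{lemma}\label{lem:low}
Let $f=0$, $E(u_0)<2e_N$ and $\lambda(t)\to0$. Then $u$ has a dominant bubble. If $N$ is bumpy, all profiles of $u$ have the same index.
\end{lemma}

\begin{proof}
Suppose \eqref{eq:dominant} fails. Then there are times $t_n\uparrow T$ and points $x_n'$ such that $\dist(x_n',x(t_n))/\lambda(t_n)\to\infty$, while $\lambda(t_n)|du(x_n',t_n)|$ stays bounded below. Rescaling at $x(t_n)$ and at $x_n'$ produces two harmonic spheres on disjoint regions. This contradicts $E(u_0)<2e_N$.

Let $\mathcal H$ be the set of harmonic maps $\omega:\R^2\to N$ with $|d\omega|\le1=|d\omega(0)|$ and $E(\omega)\le E(u_0)$. It contains all profiles. It is compact in $C^\infty(S^2,N)$, since concentration at infinity would produce a second harmonic sphere.

If $N$ is bumpy, every element of $\mathcal H$ is nondegenerate, because a multiple cover has energy at least $2e_N$. The nullity is therefore constant on $\mathcal H$, and the index is locally constant. Each $\nu_j(\omega)$ is upper semicontinuous on $\mathcal H$. By compactness, there is $c>0$ such that every nonzero value $\nu_j(\omega)$ is at most $-c$.

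By Lemma~\ref{lem:convergence}, the limit points of the continuous function $\nu_j(t)$ lie in $\{0\}\cup(-\infty,-c]$. They form an interval. Hence, for each $j$, the inequality $\nu_j(\omega)<0$ holds for all profiles or for none.
\end{proof}

\subsection{Proofs of Corollaries~\ref{cor:sphere} and~\ref{cor:dichotomy}}

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
(a) Let $\varepsilon_0>0$ be smaller than the energy of every nonconstant harmonic map from $\Sigma$ or $S^2$ into $S^n$. Consider the fields for which
\[
E(u(t))+\frac12\int_t^\infty\|f\|_2^2\,ds<\varepsilon_0\qquad\text{for some }t<T .
\]
They form an open set. For such a field, \eqref{eq:energy} keeps the energy below $\varepsilon_0$ from time $t$ on. By Lemma~\ref{lem:limits}, $T=\infty$ and every subsequential limit is constant, so $E(u(t))\to0$. By Leung's theorem, this open set contains the residual set of Theorem~\ref{thm:field}. Hence it is dense.

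(b) By \cite{Calabi}, $e_N=4\pi$, and a harmonic sphere of energy less than $8\pi$ is a conformal parametrization of a great $2$-sphere. On the round $S^2$, its Jacobi operator is the sum of a nonnegative tangential part and $n-2$ copies of $-\Delta-2$. Its index is therefore $n-2$. By Lemma~\ref{lem:low} and Theorem~\ref{thm:data}, the data for which $\lambda(t)\to0$ have codimension at least $n-2$.

For all other data, Lemma~\ref{lem:limits} shows that $T=\infty$ and that $u(t_n)$ converges smoothly to a harmonic map $u_\infty$ along some sequence. For an analytic target, such subsequential convergence implies smooth convergence of the whole flow, by Simon's theorem~\cite{Simon}. In particular, $|du|$ is bounded. If $u_\infty$ is nonconstant, then it has index $k\ge1$ by Leung's theorem, and \eqref{eq:gap} holds. By Proposition~\ref{prop:codim}, these data lie in a set of codimension at least one.
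\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
Suppose $N$ contains a stable harmonic sphere. It covers a nondegenerate sphere $\omega$ of no greater energy. The sphere $\omega$ is stable, since a section on which $Q$ is negative would pull back to the cover. As $\dim N\ge3$, its image is not all of $N$. Theorem~\ref{thm:stable} then gives an open set of data that blow up in finite time. If $E(\omega)<2e_N$, their energy can be taken below $2e_N$. This proves necessity in both (a) and (b).

Sufficiency in (a) is Theorem~\ref{thm:field}. For (b), suppose $E(u_0)<2e_N$ and $T(u_0,0)<\infty$. By Lemma~\ref{lem:low}, the flow has a dominant bubble whose profiles have a common index $k$. By hypothesis, $k\ge1$. Theorem~\ref{thm:data} shows that all such data lie in a set of codimension at least one, which is meagre.
\end{proof}

\end{document}
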